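\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{teo}{Theorem}[subsection]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem*{teon}{Theorem}
\theoremstyle{definition}
\newtheorem{defin}[teo]{Definition}
\newtheorem{rmk}[teo]{Remark}

\newcommand{\R}{\mathcal R}
\newcommand{\M}{\mathcal M}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\bG}{\bar G}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Epi}{Epi}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}

\title[Moduli of curves with a $G$-cover]{Kodaira dimension of moduli of curves with a $G$-cover, for an arbitrary finite group $G$}
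\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a finite group for which the space $\R_{g,G}^G$ of genus $g$ curves with a connected \'etale $G$-cover is non-empty. We prove that this space has a component of general type if $g\geq13$ and $|G|\geq 60$, or if $g\geq 8$ and $|G|\geq 200$. For solvable $G$ the same holds for every component. The proof goes through a criterion valid for all finite \'etale covers of the moduli stack of curves.
\end{abstract}

\maketitle

\section{Introduction}

This paper studies the Kodaira dimension of the moduli space $\R_{g,G}^G$ of smooth complex curves of genus $g$ with a connected principal $G$-bundle, with no restriction on the finite group $G$. We show that for all but finitely many pairs $(g,G)$ with $g\geq 8$, this space is empty or has a component of general type.

By the work of Harris, Mumford and Eisenbud \cite{HM,EH} and of Farkas, Jensen and Payne \cite{FJP}, the space $\M_g$ is of general type for $g\geq 22$, and then so are all its finite covers. Genera $19$ and $20$ are the subject of the recent preprint \cite{NBN}. On the other side $\M_g$ is uniruled for $g\leq 16$, the last case being due to Farkas and Verra \cite{FV}.

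A cover can be of general type when $\M_g$ is not. Such results were obtained for $G=\Z/2$ by Farkas and Ludwig \cite{FL}, and for $G=\Z/3$ by Chiodo, Eisenbud, Farkas and Schreyer in genus $g\geq12$ \cite{CEFS} and by Bruns in genus $8$ \cite{Br}. Cadorel treated full level structures of high level \cite{Cad}. Galeotti \cite{Gal} set out the problem for a general finite group, and proved that $\R_{g,S_3}^{S_3}$ is of general type for odd $g\geq 13$. The proofs for these three small groups need an effective divisor adapted to the group, together with a study of the non-canonical singularities of the compactification. Already for cyclic groups, new singularities of this kind appear as the order grows \cite{CF}. We know of no earlier result for a perfect group.

We work with an arbitrary subgroup $\Gamma$ of finite index in the mapping class group $\Mod_g$, and with the quotient $\M_\Gamma$ of Teichm\"uller space by $\Gamma$. Let $f(\Gamma)$ be the proportion of the cosets of $\Gamma$ that are fixed by a non-separating Dehn twist. It measures the part of the boundary over $\Delta_0$ along which the cover is unramified. The following criterion is part of Theorem \ref{criterion}.

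\begin{teon}
If $g\geq 8$ and $f(\Gamma)\leq 1/116$, or if $g\geq 13$ and $f(\Gamma)\leq 1/55$, then $\M_\Gamma$ is of general type.
\end{teon}

The components of $\R_{g,G}^G$ are of the form $\M_\Gamma$. We bound $f(\Gamma)$ for them by descending a chief series of $G$, and we obtain the main result, Theorem \ref{main}.

\begin{teon}
Let $G$ be a finite group such that $\R_{g,G}^G$ is non-empty. Suppose that
\[
g\geq 13\ \text{ and }\ |G|\geq 60,\qquad\text{or}\qquad g\geq 8\ \text{ and }\ |G|\geq 200.
\]
Then $\R_{g,G}^G$ has a component of general type. If $G$ is solvable, all its components are of general type.
\end{teon}

In genus $g\geq13$ this covers every non-solvable group, and leaves only solvable groups of order less than $60$. Two restrictions are unavoidable (see \S\ref{limits}). For $8\leq g\leq16$, infinitely many simple groups give a uniruled component, so one cannot ask for all components in general. For $2\leq g\leq 4$, infinitely many dihedral groups give no component of general type. We do not settle the genera $5$, $6$ and $7$, and we do not claim that $60$ and $200$ are optimal. The classification of finite simple groups is used only when $G$ is not solvable.

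We produce pluricanonical forms by comparing a space of sections with the conditions imposed at the boundary. This method is due to Tai \cite{Tai}, and Borisov used it for a finiteness theorem on subgroups of $\mathrm{Sp}_4(\Z)$ \cite{Bor}. Bakker and Grushevsky \cite{BG} combine it with Mirzakhani's results on Weil--Petersson volumes to study the slope of $\Mb_g$; we combine the same two tools on a cover. Our age computation adapts the one in \cite{HM}. On the group side we rely on Turaev's count of lifts \cite{Tur} and on character estimates in the style of Liebeck and Shalev \cite{LiSh}. Handles with trivial monodromy are exploited in a similar way in \cite{DT,GLLM}.

In \S\ref{covers} we describe $G$-covers by their monodromy and collect some counting lemmas. In \S\ref{boundary} we bound the unramified part of the boundary. The extension of pluricanonical forms is proved in \S\ref{extension}. In \S\ref{kodaira} we estimate the volume and prove both theorems.

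\section{$G$-covers and their monodromy}\label{covers}

We assume $g\geq 4$, except in Remark \ref{dihedral}.

\subsection{Monodromy description of the components}\label{monodromy}
Let $\Sigma$ be a closed oriented surface of genus $g$, with fundamental group
\[
\Pi=\langle \alpha,\beta,\alpha_2,\beta_2,\dots,\alpha_g,\beta_g\mid [\alpha,\beta][\alpha_2,\beta_2]\cdots[\alpha_g,\beta_g]\rangle,\qquad [x,y]=xyx^{-1}y^{-1}.
\]
The group $\Mod_g$ is the quotient of the group $\Aut^+(\Pi)$ of orientation preserving automorphisms by the inner ones. The automorphism $T$ that sends $\beta$ to $\beta\alpha$ and fixes the other generators is a non-separating Dehn twist.

The components of $\R_{g,G}^G$ correspond to the orbits of $\Aut^+(\Pi)$ on the set $\Epi(\Pi,G)$ of surjections. The orbit of $\rho$ gives the component $\M_{\Gamma_\rho}$, where $\Gamma_\rho\subset\Mod_g$ is the stabilizer of the $G$-conjugacy class of $\rho$. For any homomorphism $\rho\colon\Pi\to G$ we write
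\[
a=\rho(\alpha),\qquad b=\rho(\beta),\qquad H_0=\langle\rho(\alpha_j),\rho(\beta_j):j\geq2\rangle,\qquad H=\langle a,H_0\rangle .
\]

\begin{defin}
A surjection $\rho$ is \emph{fixed} if $\rho\circ T$ is conjugate to $\rho$, that is, if some $h\in G$ centralizes $H$ and satisfies $hbh^{-1}=ba$. It is \emph{redundant} if $a=1$ and $H=G$.
\end{defin}

\begin{rmk}\label{basic}
Both properties pass to quotients of $G$. If $\rho$ is fixed and $H=G$, then $h$ is central, so $\rho$ is redundant. The number $f(\Gamma_\rho)$ is the proportion of fixed elements in the orbit of $\rho$.
\end{rmk}

Cut $\Sigma$ along the curve of $T$, keep the base point on the boundary circle $\alpha$, and drag the other boundary circle along a loop. We call the resulting automorphisms of $\Pi$ \emph{slides}. They form a group and commute with $T$. They fix $\alpha$ and preserve the fundamental group $\langle\alpha,\alpha_2,\dots,\beta_g\rangle$ of the cut surface. So a slide changes neither $a$, nor $H$, nor the property of being fixed.

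The quotient of $\Pi$ by the normal closure of $\alpha$ is $\Pi'*\langle\beta\rangle$, where $\Pi'$ is the surface group of genus $g-1$. On this quotient a slide fixes $\Pi'$ pointwise and sends $\beta$ to $w\beta$ with $w\in\Pi'$, and every $w$ occurs. In particular a slide takes any redundant surjection to one with $a=b=1$.

\subsection{Counting lifts}
The \emph{class} of $\rho\colon\Pi\to G$ is $\rho_*[\Sigma]\in H_2(G,\Z)$. If $\widetilde G\to G$ is a Schur cover, with kernel $H_2(G,\Z)$, the class is the product of the commutators of lifts to $\widetilde G$ of the images of the generators.

\begin{lemma}\label{gaschutz}
Let $G\to Q$ be a surjection of finite groups. The number of lifts of $\bar\rho\in\Epi(\Pi,Q)$ to a surjection onto $G$ depends only on the class of $\bar\rho$.
\end{lemma}

\begin{proof}
Turaev proves this for the number of all lifts, surjective or not \cite{Tur}. That number is the sum, over the subgroups $M\subset G$ that map onto $Q$, of the number of lifts with image $M$. The lemma follows by induction on $|G|$.
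\end{proof}

We also need the following variant of the formulas of Frobenius, Mednykh and Turaev.

\begin{lemma}\label{fourier}
Let $L$ be a normal subgroup of a finite group $M$, let $x_j,y_j\in M$ for $1\leq j\leq m$, and let $z\in L\prod_j[x_j,y_j]$. The number of solutions of $\prod_j[x_j',y_j']=z$ with $x_j'\in x_jL$ and $y_j'\in y_jL$ is
\[
|L|^{2m-1}\sum_\chi c_\chi\,\chi(1)^{2-2m},\qquad c_1=1,\quad |c_\chi|\leq 1,
\]
where $\chi$ runs over the irreducible characters of $L$ that are invariant under all $x_j,y_j$.
\end{lemma}

\begin{proof}
Choose the $x_j',y_j'$ uniformly and put $w=\prod[x_j',y_j']$. Then
\[
|L|\Pr(w=z)=\sum_{\chi\in\Irr L}\chi(1)\,\E\,\chi(wz^{-1}).
\]
Suppose $\chi$ is not invariant, and let $(x,y)$ be the first pair that does not fix it. Write $x'=ux$ and $y'=yv$ with $u,v\in L$. By Schur orthogonality, the mean over $u$ vanishes unless $xyx^{-1}$ fixes $\chi$. In that case the mean over $v$ vanishes unless $xy$ fixes $\chi$. These two elements generate $\langle x,y\rangle$, so the mean is zero.

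If $\chi$ is invariant, its unitary representation $\varrho$ extends to a projective unitary representation of $\langle L,x_j,y_j\rangle$ whose cocycle depends only on the cosets of $L$. By Schur orthogonality,
\[
\E\,[\varrho(x'),\varrho(y')]=\chi(1)^{-1}\,\E\big(\tr\varrho(y')\cdot\varrho(y')^{-1}\big)=\chi(1)^{-2}\,\mathrm{Id}.
\]
Hence $\E\,\varrho(wz^{-1})$ is $\chi(1)^{-2m}$ times a unitary matrix, which gives the formula.
\end{proof}

For a finite group $L$ put $\zeta(L)=\sum_{\chi\in\Irr L}\chi(1)^{-4}$.

\begin{lemma}\label{zeta}
\textup{(i)} If $L$ has index $n$ in $P$, then $\zeta(L)\leq n^5\zeta(P)$.

\textup{(ii)} The Schur cover $\widetilde S$ of a non-abelian finite simple group $S$ satisfies $\zeta(\widetilde S)\leq 2$.
\end{lemma}

\begin{proof}
(i) If $\chi$ is a constituent of the restriction of $\psi\in\Irr P$, then $\chi(1)\geq\psi(1)/n$. In particular this restriction has at most $n$ constituents.

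(ii) Let $k$ be the number of conjugacy classes of $\widetilde S$, and $e$ the least degree of a non-trivial irreducible character. For $S=A_r$ with $r\geq8$ we have $e\geq7$, and there are at most $x^{5/2}$ irreducible characters of degree at most $x$ \cite[Theorem 1.1(ii)]{GLT}. So $\zeta(\widetilde S)-1\leq\int_7^\infty4x^{-5/2}dx<1$.

In the other cases it is enough to see that $k\leq e^4$. Let $S$ be of Lie type over $\F_q$, with non-exceptional multiplier, and let $r$ be the rank of the algebraic group. Then $k\leq 27.2\,q^r$ by \cite[Theorem 1.1]{FG}, and $e\geq(q^r-1)/2$ by \cite{LaSe}. Hence $k\leq27.2(2e+1)\leq e^4$ when $e\geq4$. There remain $A_5$, $A_6$, $A_7$, $\mathrm{PSL}_2(7)$, the other groups with exceptional multiplier, the Tits group and the sporadic groups. For these the inequality is read from \cite{Atlas}. The first four have $(k,e)=(9,2)$, $(31,3)$, $(40,4)$ and $(11,3)$.
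\end{proof}

\section{Structure of the boundary}\label{boundary}

We first describe the divisor whose degree is measured by $f(\Gamma)$. We then estimate this degree for the components of $\R_{g,G}^G$, one chief factor of $G$ at a time.

\subsection{The unramified boundary divisor}\label{local}
Let $\nu\colon X\to\Mb_g$ be the normalization of the coarse moduli space in the function field of $\M_\Gamma$. We write $\lambda$, $\delta_i$ and $\delta=\sum\delta_i$ for the usual classes on the stack and for their pullbacks to $X$.

\begin{defin}
We denote by $D\subset X$ the sum of the prime divisors over $\Delta_0$ along which $\nu$ is unramified.
\end{defin}

The points of $X$ over a general point of $\Delta_0$ are the orbits of $T$ on the cosets of $\Gamma$. Therefore $D$ has degree $f(\Gamma)\deg\nu$ over $\Delta_0$.

Let $C$ be a stable curve, and let $t_1,\dots,t_k$ be the smoothing parameters of its nodes on the polydisc $\Def(C)$. Near a point over $[C]$, the space $X$ is a finite quotient of a connected normal cover $U\to\Def(C)$ which is \'etale outside $t_1\cdots t_k=0$. The monodromy of this cover is abelian, so the twist at each node fixes all the sheets of $U$ or none. Hence the equation of $D$ on $U$ is the product of the $t_i$ over the non-separating nodes whose twist fixes the sheets. In particular $D$ is $\mathbb Q$-Cartier.

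\subsection{The case of an abelian chief factor}
We write $|Q|_p$ for the $p$-part of the order of a group $Q$.

\begin{lemma}\label{abelian}
Let $V$ be an abelian minimal normal subgroup of $G$, of exponent $p$, and let $\bG=G/V$. Take any $\Aut^+(\Pi)$-invariant probability measure on $\Epi(\Pi,G)$, and condition it on the reduction modulo $V$ being a given redundant surjection $\bar\rho$.

\textup{(i)} If $|V|=p$, then $\Pr(a=1)\leq1/p$. In general
\[
\Pr(a=1)\leq\frac1{|V|}\Big(1+\frac{|\bG|}{3\cdot4^{g-3}}\Big).
\]

\textup{(ii)} If $V$ is central, then $\Pr(H\neq G)\leq|\bG|_p^2/p^{2g-1}$, and this probability is zero if moreover $V\subset[G,G]$. If $V$ is not central, then $\Pr(H\neq G)\leq|\bG|^2/(4\cdot3^{2g-4})$.
\end{lemma}

\begin{proof}
After a slide we may assume $\bar\rho(\alpha)=\bar\rho(\beta)=1$. We write $V$ additively.

\emph{The action of slides.} The $\bG$-cover $\widetilde\Sigma$ of $\Sigma$ is obtained by attaching $|\bG|$ handles to a connected $\bG$-cover $\widetilde\Sigma'$ of the surface of genus $g-1$. Thus
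\[
H_1(\widetilde\Sigma,\F_p)=\F_p[\bG]\tilde\alpha\oplus\F_p[\bG]\tilde\beta\oplus\Lambda,\qquad\Lambda=H_1(\widetilde\Sigma',\F_p),
\]
where $\tilde\alpha\cdot\tilde\beta=1$ and $\Lambda$ is orthogonal to the first two summands. The restriction of $\rho$ to $\ker\bar\rho$ is a non-zero equivariant map from this module to $V$. We record it as a triple $(a,b,\mu)$ with $\mu\in\Hom_{\bG}(\Lambda,V)$. We have $H\neq G$ exactly when $a=0$ and $\mu=0$. A mapping class of the first handle sends $(a,b,\mu)$ to $(b,-a,\mu)$. So it is enough to bound $\Pr(b=0)$ and $\Pr(b=0,\mu=0)$.

Consider the slides $\phi$ with $w\in\ker(\Pi'\to\bG)$, and let $r\in\Lambda$ be the class of $w$. These slides preserve $\bar\rho$, and $\phi\mapsto r$ is a surjective homomorphism. Such a slide acts equivariantly on homology and fixes $\tilde\alpha$. Modulo $\F_p[\bG]\tilde\alpha$, it fixes $\Lambda$ and sends $\tilde\beta$ to $\tilde\beta+r$. Since it preserves the intersection form, its effect on triples is
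\begin{equation}\label{eichler}
(a,b,\mu)\longmapsto\big(a,\ b+\mu(r)+c_\phi a,\ \mu+\langle\,\cdot\,,r\rangle a\big),\qquad\langle m,r\rangle=-\sum_{s\in\bG}(m\cdot sr)\,s,
\end{equation}
for some $c_\phi\in\F_p[\bG]$. By invariance of the measure, we may fix one triple and apply to it a uniform element $\phi$ of the finite group that these slides induce on $H_1(\widetilde\Sigma,\F_p)$.

If $a=0$ and $\mu\neq0$, then $\mu$ is surjective and does not change, and the new $b$ is uniform in $V$. If $a=0$ and $\mu=0$, then $b$ is non-zero and does not change. The required bounds hold in both cases, so we assume $a\neq0$.

\emph{A rank estimate.} For non-zero $\ell\in V^*$ consider the bilinear form $\omega_\ell(m,r)=\ell(\langle m,r\rangle a)$ on $\Lambda$. Up to sign it is the Poincar\'e pairing of $m\otimes\ell\in H_1(\Pi',V^*)$ with $r\otimes a\in H_1(\Pi',V)$. There is an exact sequence
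\[
(\Lambda\otimes V)_{\bG}\to H_1(\Pi',V)\to H_1(\bG,V)\to0.
\]
Since $a$ generates $V$, the classes $r\otimes a$ form a subgroup of index $|H_1(\bG,V)|=|H^1(\bG,V^*)|$. The same holds for the classes $m\otimes\ell$, with $V$ and $V^*$ exchanged. Therefore
\[
p^{\operatorname{rk}\omega_\ell}\geq\Theta:=\frac{|H_1(\Pi',V)|}{|H^1(\bG,V)|\,|H^1(\bG,V^*)|}.
\]
By \eqref{eichler}, the new $\mu$ vanishes with probability at most $1/\Theta$.

Let $b_\phi$ be the new value of $b$, and let $F(\phi)=\exp(2\pi i\,\ell(b_\phi)/p)$. By \eqref{eichler}, the difference $\ell(b_{\phi\phi'})-\ell(b_\phi)$ is $\omega_\ell(r',r)$ plus a term that depends only on $\phi'$. Averaging first over $\phi$ gives
\[
|\E F|^2=\E_{\phi'}\E_\phi\,F(\phi\phi')\overline{F(\phi)}\leq\Pr\big(\omega_\ell(r',\cdot)=0\big)\leq1/\Theta.
\]
Fourier inversion on $V$ now shows
\begin{equation}\label{twobounds}
\Pr(b=0)\leq|V|^{-1}+\Theta^{-1/2},\qquad\Pr(b=0,\mu=0)\leq\Theta^{-1}.
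\end{equation}
If $|V|=p$, we also average over the powers of $T$, which sends $(a,b,\mu)$ to $(a,b+a,\mu)$. The two bounds then become $1/p$ and $1/(p\Theta)$.

\emph{The size of $\Theta$.} If $V$ is central, then $|V|=p$ and $\Theta\geq p^{2g-2}/|\bG|_p^2$. In this case $HV=G$ gives $[G,G]\subset H$, so $V\subset[G,G]$ forces $H=G$.

If $V$ is not central, then $|H_1(\Pi',V)|=|V|^{2g-4}$. Let $J$ be the kernel of the action of $\bG$ on $V$. Inflation and restriction give
\[
|H^1(\bG,V)|\leq|H^1(\bG/J,V)|\cdot|\Hom_{\bG}(J,V)|.
\]
The last factor is at most $|J|$: if it has dimension $d$ over the field $\mathrm{End}_{\bG}(V)$, then $J$ maps onto $V^d$. If $\bG/J$ is solvable, it has a non-trivial normal subgroup of order prime to $p$, so $H^1(\bG/J,V)=0$. Otherwise $|V|\geq8$ and $|\bG/J|\geq60$, and $|H^1(\bG/J,V)|\leq|V|$ by the theorem of Aschbacher and Guralnick on faithful irreducible modules \cite{AG}. The same bounds hold for $V^*$.

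For $|V|=p$ we have $p\geq3$ and $|\bG/J|\geq2$. For $|V|>p$ we have $|V|\geq4$ and $|\bG/J|\geq3$. In these two cases we obtain respectively
\[
\Theta^{1/2}\geq\frac{2\cdot3^{g-2}}{|\bG|},\qquad\Theta^{1/2}\geq\frac{3\cdot4^{g-3}\,|V|}{|\bG|}\geq\frac{2\cdot3^{g-2}}{|\bG|}.
\]
Together with \eqref{twobounds} this proves the lemma.
\end{proof}

\subsection{The case of a non-abelian chief factor}
Let $g\geq8$, and put
\[
\epsilon=2^{8-2g}\leq1/256,\qquad\vartheta=2\cdot5^{8-2g}.
\]
Note that $180\,\vartheta\leq\epsilon/4$.

\begin{lemma}\label{nonabelian}
Let $N$ be a non-abelian minimal normal subgroup of $G$, and let $\bar\rho$ be a redundant surjection onto $\bG=G/N$. Suppose $\bar\rho$ has a surjective lift of class $\tau\in H_2(G,\Z)$, and choose $\rho$ uniformly among these lifts.

\textup{(i)} $\Pr(\rho\text{ is fixed})\leq1.82/|N|+2\vartheta|\bG|$.

\textup{(ii)} If $|G|<360$, then
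\[
\Pr(a=1)\leq\frac{1+3\epsilon}{|N|},\qquad\Pr(\rho\text{ is fixed but not redundant})\leq5\vartheta|\bG|.
\]
\end{lemma}

\begin{proof}
After a slide we may assume $\bar\rho(\beta)=1$, so that $a,b\in N$. Write $N=S^k$ with $S$ simple. A subgroup $M$ with $MN=G$ is called a supplement, and it permutes the $k$ factors transitively. For every lift of $\bar\rho$, the subgroup $H_0$ is a supplement.

Let $M$ be a proper supplement. Either all the projections of $M\cap N$ to the factors are proper, or all are surjective. In the second case Scott's lemma says that $M\cap N$ is a product of diagonal copies of $S$, along a $\bG$-invariant partition of the factors into blocks of size at least $2$. In both cases
\begin{equation}\label{index}
[G:M]\geq5^k.
\end{equation}

\emph{Lifts with given $(a,b)$.} Here we count all lifts of class $\tau$, surjective or not. Let $P$ be the commutator subgroup of the preimage of $N$ in a Schur cover $\widetilde G$. It is a perfect central extension of $N$, hence a quotient of $\widetilde S^k$, and $\zeta(P)\leq2^k$ by Lemma \ref{zeta}. Take one lift of class $\tau$, and let $x_j,y_j\in\widetilde G$ lie over its values on $\alpha_j,\beta_j$. The lifts of class $\tau$ with given $(a,b)\in N^2$ correspond, with constant multiplicity, to the solutions of
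\[
\prod_{j\geq2}[x_j',y_j']=[\tilde a,\tilde b]^{-1}\tau,\qquad x_j'\in x_jP,\quad y_j'\in y_jP.
\]
We apply Lemma \ref{fourier} with $m=g-1$. An invariant character of $P$ is a product $\chi_1\otimes\dots\otimes\chi_k$, and it is determined by $\chi_1\in\Irr\widetilde S$. So the non-trivial characters contribute at most $2^{8-2g}(\zeta(\widetilde S)-1)\leq\epsilon$ in absolute value. We can also apply Lemma \ref{fourier} inside the preimage of a supplement of index $n$, with $L$ its intersection with $P$. Since $\zeta(L)\leq n^52^k$, we obtain a constant $c>0$ such that for each $(a,b)\in N^2$:
\begin{enumerate}
\item[(A)] the number of lifts of class $\tau$ lies between $c(1-\epsilon)$ and $c(1+\epsilon)$;
\item[(B)] at most $c\,2^kn^{8-2g}$ of them have $H_0$ inside a given proper supplement of index $n$. By \eqref{index} this number is at most $c\vartheta$.
\end{enumerate}

\emph{Surjective lifts.} Two random elements generate $S$ with probability at least $53/90$ \cite{MQR}. Suppose that the first coordinates of $a$ and $b$ generate $S$ and that the lift is not surjective. Then $a$ and $b$ lie in a product of diagonals, and we may take its partition to be minimal among the invariant partitions with blocks of size at least $2$. There are at most $k-1$ minimal partitions, because their blocks through the first factor meet pairwise only in that factor. Moreover $|\Aut S|\leq|S|^2/30$ \cite{Qu}. So the proportion of pairs $(a,b)$ that lie in such a product is at most $(k-1)30^{-k/2}\leq1/30$. For a proportion at least $53/90-1/30=5/9$ of the pairs, every lift is therefore surjective. By (A) there are at least $\frac59(1-\epsilon)c|N|^2$ surjective lifts.

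\emph{Fixed lifts.} By (A), at most $(1+\epsilon)c|N|$ lifts have $a=1$. If $\rho$ is fixed and $a\neq1$, the element $h$ is not central, and its centralizer is a proper supplement containing $H_0$. The pair $(h,b)$ determines $a$. By (B) there are at most $|G||N|c\vartheta$ such lifts. Dividing by the number of surjective lifts gives (i).

Now let $|G|<360$. Then $N$ is $A_5$ or $\mathrm{PSL}_2(7)$, which have $59$ and $179$ subgroups, and $|\bG|\leq5$. A proper supplement either lies in the normalizer of a proper non-trivial subgroup of $N$, or is one of at most $|N|^2$ complements, each of index $|N|$. By (B), for each $(a,b)$ at most
\[
177c\vartheta+2c|N|^{10-2g}\leq180c\vartheta
\]
lifts have $H_0\neq G$. So there are at least $(1-\frac54\epsilon)c|N|^2$ surjective lifts. Among them, at most $(|\bG|+3)\vartheta c|N|^2$ are fixed but not redundant. This gives (ii).
\end{proof}

\subsection{The degree of the unramified boundary}
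Put
\begin{equation}\label{constants}
(B,n_0)=(200,116)\ \text{ if }8\leq g\leq12,\qquad(B,n_0)=(60,55)\ \text{ if }g\geq13.
\end{equation}

\begin{prop}\label{density}
Let $g\geq8$, and let $G$ be a finite quotient of $\Pi$ with $|G|\geq B$. Then $f(\Gamma_\rho)\leq1/n_0$ for some $\rho\in\Epi(\Pi,G)$. If $G$ is solvable, this holds for every $\rho$.
\end{prop}

\begin{proof}
If $G$ is solvable, choose $\rho$ uniformly in any given orbit. Otherwise choose it uniformly in $\Epi(\Pi,G)$. By Remark \ref{basic}, it is enough to show that $\rho$ is fixed with probability at most $1/n_0$.

If $\rho$ is fixed, then $\alpha$ has trivial image in $G^{\rm ab}$. We claim that on each orbit this has probability at most $1/|G^{\rm ab}|$. Indeed, the orbit of $\alpha$ in $H_1(\Sigma,\Z/n)$ is the set of primitive vectors, and we can treat each prime separately. If $n$ is a power of $p$ and $H_1(\Sigma,\Z/n)\to A$ is surjective, a random vector lies in the kernel with probability $1/|A|$. A random multiple of $p$ does so with probability $1/|pA|\geq1/|A|$, and the claim follows. So we may assume $|G^{\rm ab}|<n_0$.

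A chief series of $G$ through $[G,G]$ gives quotients $1=G_0,G_1,G_2,\dots$ of $G$, one of which is $G^{\rm ab}$, such that the kernel $V_i$ of $G_i\to G_{i-1}$ is minimal normal. Stop at the first index $r$ with $|G_r|\geq B$. Let $\rho_i$ be the surjection onto $G_i$ induced by $\rho$. Its law is invariant, so Lemma \ref{abelian} applies when $V_i$ is abelian. When $V_i$ is not abelian, $G$ is not solvable, and by Lemma \ref{gaschutz} the law of $\rho_i$ is uniform on each class. So Lemma \ref{nonabelian} applies after conditioning on $\rho_{i-1}$ and on the class of $\rho_i$. Put
\begin{align*}
u_i&=|G_i|\cdot\Pr(\rho_i\text{ is redundant}),\\
e_i&=\Pr(\rho_{i-1}\text{ is redundant, and }\rho_i\text{ is fixed but not redundant}).
\end{align*}
We have $u_0=1$ and
\begin{equation}\label{chain}
\Pr(\rho\text{ is fixed})\leq\frac{u_r}{|G_r|}+\sum_{i=1}^re_i.
\end{equation}

Call a non-abelian step \emph{small} if $|G_i|<360$, and \emph{large} otherwise. There is at most one small step, and only the last step can be large. The sum of $|G_{i-1}|$ over the steps with $|V_i|\geq3$ is less than $3B/2$. Hence Lemmas \ref{abelian}(i) and \ref{nonabelian}(ii) give, for every step that is not large,
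\[
u_i\leq u:=(1+3\epsilon)\exp\Big(\frac{B}{2\cdot4^{g-3}}\Big).
\]
We now bound the terms of \eqref{chain}. By Remark \ref{basic}, a fixed surjection that is not redundant has $H\neq G_i$.
\begin{itemize}
\item For the steps up to $G^{\rm ab}$ we have $u_{i-1}\leq1$, so $e_i\leq|G_{i-1}|_p/p^{2g-1}$. As $|G^{\rm ab}|\leq115$, these add up to at most $63/2^{2g-1}+115/3^{2g-1}<2^{7-2g}$.
\item A later central step has $V_i\subset[G_i,G_i]$, so $e_i=0$.
\item The non-central abelian steps add up to at most $\frac32Bu/(4\cdot3^{2g-4})$.
\item A small step has $e_i\leq5u\vartheta$.
\item If the last step is not large, then $u_r/|G_r|\leq u/B$. If it is large, Lemma \ref{nonabelian}(i) gives $u_r/|G_r|+e_r\leq u(1.82/360+2\vartheta)\leq u/197+2u\vartheta$.
\end{itemize}
Altogether
\[
\Pr(\rho\text{ is fixed})\leq\frac{u}{\min(B,197)}+2^{7-2g}+\frac{3Bu}{8\cdot3^{2g-4}}+7u\vartheta.
\]
For $g\geq8$ and $B=200$ we have $u<1.12$, and the right hand side is less than
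\[
0.00569+0.00196+0.00016+0.00005<1/116.
\]
For $g\geq13$ and $B=60$ we have $u<1.001$, and it is less than $0.0168<1/55$.
\end{proof}

\section{Extension of pluricanonical forms}\label{extension}

We do not classify the singularities of $X$. We impose instead an order of vanishing at the boundary, and show that it suffices for every $\Gamma$.

\subsection{A weighted age inequality}
A linear map of finite order with eigenvalues $e^{2\pi i\theta_j}$, $0\leq\theta_j<1$, has \emph{age} $\sum\theta_j$. We use the following fact \cite[\S1, Proposition 3]{HM}. A non-trivial automorphism of a smooth curve $Z$ of genus at least $2$ has age at least $1$ on $H^1(T_Z)$, with three exceptions. The hyperelliptic involution in genus $2$ has age $0$. A bielliptic involution in genus $2$ and the hyperelliptic involution in genus $3$ have age $1/2$.

Let $\sigma$ be an automorphism of a stable curve $C$. We identify a component $Z$ of $C$ with its normalization, and call \emph{branches} the points of the divisor $B_Z\subset Z$ over the nodes. For a $\sigma$-orbit $O$ of nodes, let $\sigma^{|O|}$ act on their smoothing parameters by $e^{2\pi i\theta_O}$, with $0\leq\theta_O<1$. Put $w_O=4$ if these nodes are separating, and $w_O=1/2$ otherwise. Let $\Omega^{\log}$ be the bundle of $1$-forms on $\Def(C)$ with logarithmic poles along the boundary. Taking residues shows that its fibre at the origin satisfies
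\[
\age(\sigma\,|\,\Omega^{\log})=\age\Big(\sigma\,\Big|\,\bigoplus_ZH^1(T_Z(-B_Z))\Big)+\sum_O\frac{|O|-1}2,
\]
where $\sigma$ acts on forms by pullback and on tangent vectors by its differential.

\begin{lemma}\label{weighted}
If $C$ has genus $g\geq4$ and $\sigma\neq1$, then
\[
A(\sigma):=\age(\sigma\,|\,\Omega^{\log})+\sum_Ow_O\theta_O\geq1.
\]
\end{lemma}

\begin{proof}
An orbit with $\theta_O=0$ can be smoothed equivariantly, and this does not change $A(\sigma)$. So we assume that every $\theta_O$ is non-zero, and that $A(\sigma)<1$. Then $\sigma$ fixes all nodes, except possibly for one exchanged pair. We will use that if an automorphism fixes a node and exchanges its branches, then it acts on the smoothing parameter as its square acts on the tangent line to a branch.

\emph{Every component is preserved.} Suppose $\sigma Z\neq Z$. The exchanged nodes have at most two branches on $Z$, and a component with only those branches has positive genus. In that case $Z$ has moduli, and its orbit contributes at least $1/2$, in addition to the $1/2$ of the exchanged pair. So $Z$ carries a fixed node $q$. This node joins $Z$ to $\sigma Z$, and $\sigma^2Z=Z$. The two components contribute at least $\frac12h^1(T_Z(-B_Z))$.

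If all nodes are fixed, then $C=Z\cup\sigma Z$ and $h^1(T_Z(-B_Z))\leq1$, so $g\leq3$. If a pair is exchanged, then $Z$ is rational with three branches. Since $\theta_q\neq0$, the automorphism $\sigma^2$ is not trivial on $Z$, so it exchanges the other two branches. As $\sigma^2$ fixes every node, these two branches form a node, and $g=2$. Both cases are excluded.

\emph{Every branch is fixed.} Suppose not. Since the corresponding $\theta_O$ is non-zero, some branch $x$ on a component $Z$ has an orbit of length $j\in\{2,4\}$ with $\sigma^j|_Z\neq1$. Then $\sigma|_Z$ is not an involution, so $Z$ has genus at most $1$. No such orbit exists on a rational curve, or for a translation. Hence $Z$ has genus $1$, $j=2$, and $\sigma|_Z$ has order $4$ or $6$.

Let $e^{2\pi i\theta}$, $0<\theta<1$, be its eigenvalue on $H^0(T_Z)$. The age on $H^1(T_Z(-x-\sigma x))$ is $\{2\theta\}+\{\theta+\frac12\}$, where braces denote fractional parts. This is at least $1$ unless $\theta=3/4$, when it is $3/4$. A further orbit of branches on $Z$ would add at least $3/4$, and an exchanged pair of nodes would add $1/2$. So $x$ and $\sigma x$ are the only branches on $Z$ and they form a node. This gives $g=2$, which is excluded.

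\emph{Conclusion.} The curve $C$ is singular, by the fact quoted above. Call a component \emph{active} if $\sigma$ is not the identity on it. A rational component has three fixed points, so it is not active. An active component of genus $1$ with $k$ branches contributes $\{2\theta\}+(k-1)\theta$, and $k=1$ if the order is $6$. For an involution in higher genus, each branch adds $1/2$ to the age on $H^1(T_Z)$. So an active component is one of the following:
\begin{enumerate}
\item an elliptic tail;
\item a genus $1$ component with two branches and $\theta\in\{1/4,1/2\}$;
\item a genus $2$ tail with its hyperelliptic involution, for which we put $\theta=1/2$.
\end{enumerate}
A component of type (2) or (3) contributes $1-\theta\geq1/2$, so there is at most one. An active elliptic tail attached to an inactive component contributes, with its node, $\{2\theta\}+4\theta\geq1$. Two elliptic tails cannot meet. Hence there is exactly one component $Z$ of type (2) or (3), and every other active component is an elliptic tail attached to $Z$.

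As $g\geq4$, the component $Z$ meets an inactive component, at a node with $\theta_O=\theta$. If this node is separating, it adds $4\theta$. Otherwise $Z$ is of type (2) and its second node is also non-separating, so it also lies on an inactive component. The two nodes then add $\theta$. In both cases $A(\sigma)\geq1$, a contradiction.
\end{proof}

\subsection{The extension criterion}
On $X$ consider the class
\[
K^-=13\lambda-\tfrac32\delta_0-\tfrac12D-5\sum_{i\geq1}\delta_i.
\]

\begin{teo}\label{extend}
Let $\widehat X\to X$ be a desingularization. For sufficiently divisible $m$ there is an injection $H^0(X,mK^-)\to H^0(\widehat X,mK_{\widehat X})$. In particular, if $K^-$ is big, then $\M_\Gamma$ is of general type.
\end{teo}

\begin{proof}
The log canonical class of the stack of stable curves is $13\lambda-\delta$ \cite{HM}. So a section of $mK^-$ is a rational $m$-canonical form $\eta$ on $X$. On each chart $U\to\Def(C)$ of \S\ref{local} it has the shape
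\[
\eta=F\cdot\prod_it_i^{mw_i}\cdot(\omega_1\wedge\dots\wedge\omega_{3g-3})^{m}.
\]
Here $F$ is holomorphic and the $\omega_j$ are a basis of $\Omega^{\log}$. The weight $w_i$ is $4$ for a separating node, $1$ for a node in the equation of $D$, and $1/2$ otherwise.

We show that $\eta$ is regular along any prime divisor $E\subset\widehat X$. Take coordinates $(t,y)$ at a general point of $E=\{t=0\}$, such that the points with $t\neq0$ parametrize smooth curves without automorphisms. After a base change $t=z^n$, stable reduction gives a map to some $\Def(C)$. It is equivariant for $z\mapsto e^{2\pi i/n}z$ and an automorphism $\sigma$ of $C$. Let $nc_i>0$ be the order of $t_i$ along $z=0$. Equivariance gives $\sum_{i\in O}c_i\equiv\theta_O\pmod1$ for each orbit $O$, so this sum is at least $\theta_O$.

Choose the $\omega_j$ to be eigenvectors of $\sigma$, with eigenvalues $e^{2\pi i\theta_j}$, $0\leq\theta_j<1$. The pullback of $\omega_j$ is a logarithmic form. Its coefficients in the invariant basis $dz/z,dy$ are divisible by $z^{n\theta_j}$. Hence
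\[
\eta=O(|t|^{mv})\Big(\frac{dt}t\wedge dy\Big)^m,\qquad v=\age(\sigma\,|\,\Omega^{\log})+\sum_iw_ic_i,
\]
and $\eta$ is regular along $E$ if $v\geq1$.

If $\sigma\neq1$, then $v\geq A(\sigma)\geq1$ by Lemma \ref{weighted}. If $\sigma=1$, we can take $n=1$, and the $c_i$ are positive integers. For smooth $C$ the form $\eta$ is then the pullback of a holomorphic form. For singular $C$, the inequality $v<1$ would require a single node, non-separating, with $c_1=1$ and $w_1=1/2$. But then the monodromy around $E$ is the twist at this node, and it fixes a sheet of $U$ because the family lifts to $\M_\Gamma$. So $w_1=1$, and $v\geq1$ in this case too.
\end{proof}

\section{Computing the Kodaira dimension}\label{kodaira}

It remains to prove that $K^-$ is big when $f(\Gamma)$ is small. We first find how much of $D$ can be subtracted from an ample class.

\subsection{Weil--Petersson volumes}
Let $\kappa$ be the class $\kappa_1$ on $\Mb_{g,n}$. We recall some standard facts from \cite{ACG}. The class $\kappa$ is ample, it pulls back to $\kappa$ under the gluing map $\Mb_{g-1,n+2}\to\Mb_{g,n}$, and it equals $12\lambda-\delta$ when $n=0$. The classes $\psi_i$ are nef. The forgetful map $q\colon\Mb_{g,n+1}\to\Mb_{g,n}$ satisfies
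\begin{equation}\label{forget}
\kappa=q^*\kappa+\psi_{n+1},\qquad q_*\psi_{n+1}=2g-2+n,\qquad q_*\psi_{n+1}^2=\kappa.
\end{equation}
By Mirzakhani \cite{Mi1}, the Weil--Petersson volume polynomial is
\[
V_{g,n}(L_1,\dots,L_n)=\frac1{(3g-3+n)!}\int_{\Mb_{g,n}}\Big(2\pi^2\kappa+\frac12\sum L_i^2\psi_i\Big)^{3g-3+n}.
\]
Write $V_{g,n}$ for its value at the origin. We use the two inequalities
\begin{equation}\label{wp}
V_{g-1,4}\leq V_{g,2},\qquad V_{g,n}(L_1,\dots,L_n)\leq V_{g,n}\prod_i\frac{\sinh(L_i/2)}{L_i/2}.
\end{equation}
The first is in \cite[Lemma 3.2]{Mi2}, and the second is proved in \cite{NWX}. Define
\[
\Phi(c)=\int_0^{2\pi\sqrt c}\frac{\cosh L-1}L\,dL=\sum_{j\geq1}\frac{(4\pi^2c)^j}{2j\,(2j)!}.
\]

\begin{prop}\label{volume}
If $c>0$ and $f(\Gamma)\Phi(c)<1$, then $\kappa-\frac{g-1}g\,cD$ is pseudo-effective on $X$.
\end{prop}

\begin{proof}
To use the first inequality of \eqref{wp}, we add two marked points. Let $X_n$ be the normalization of $\Mb_{g,n}$ in the pullback of the cover, and denote the pullback of $D$ again by $D$. The description of \S\ref{local} holds on $X_2$. Put $f=f(\Gamma)$, $k=\deg\nu$, $d=\dim X_2=3g-1$, and $\xi_t=\kappa-tD$ on $X_2$.

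Let $D_j$ be a component of $D$. Normalizing and choosing a branch at the node gives a finite cover of $D_j$ that maps to $\Mb_{g-1,4}$. On this cover $\delta_0$ restricts to $-\psi_3-\psi_4+\Delta'$, where the local equation of $\Delta'$ is the product of the smoothing parameters of the other non-separating nodes. The local equation of $\delta_0-D$ is a product of some of these same parameters. So $D$ restricts to $-\psi_3-\psi_4$ plus an effective divisor. The gluing map has degree $2$ onto its image, and $\kappa+t\psi_3+t\psi_4$ is nef for $t\geq0$. Therefore
\[
\sum_j\vol(\xi_t|_{D_j})\leq\frac{fk}2\int_{\Mb_{g-1,4}}(\kappa+t\psi_3+t\psi_4)^{d-1}.
\]

By \cite[Theorem A and Corollary C]{BFJ}, the volume is $C^1$ on the big cone of a smooth projective variety of dimension $d$. Its derivative in the direction of a prime divisor is $d$ times the restricted volume, which is at most the volume of the restriction. We apply this on a desingularization of $X_2$, where the exceptional divisors contribute zero. As long as $\xi_t$ is big, we get
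\[
\frac d{dt}\vol(\xi_t)\geq-\frac{fkd}2\int_{\Mb_{g-1,4}}(\kappa+t\psi_3+t\psi_4)^{d-1}.
\]
We have $\vol(\xi_0)=k\,d!\,V_{g,2}/(2\pi^2)^d$. Substituting $t=L^2/4\pi^2$ and using \eqref{wp} gives
\[
\frac{\vol(\xi_t)}{\vol(\xi_0)}\geq1-\frac f{2V_{g,2}}\int_0^{2\pi\sqrt t}V_{g-1,4}(0,0,L,L)\,L\,dL\geq1-f\,\Phi(t).
\]
By continuity of the volume, $\xi_t$ is big for all $t\leq c$.

We now remove the marked points. Suppose $\kappa-tD$ is pseudo-effective on $X_{n+1}$. Intersect it with the nef class $\psi_{n+1}$ and push forward. By \eqref{forget}, the class
\[
(2g-1+n)\kappa-(2g-2+n)\,tD
\]
is pseudo-effective on $X_n$. Doing this for $n=1$ and $n=0$ multiplies $c$ by $\frac{2g-1}{2g}\cdot\frac{2g-2}{2g-1}=\frac{g-1}g$.
\end{proof}

\subsection{Bigness and proof of the main theorem}
By \cite{HM,EH}, there is an effective $\mathbb Q$-divisor on $\Mb_g$ of class
\[
E_g=s\lambda-\delta_0-\sum_{i\geq1}b_i\delta_i,\qquad b_i\geq b_1=12-s.
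\]
If $g+1$ is composite we take a Brill--Noether divisor, with $s=6+\frac{12}{g+1}$. Otherwise $g$ is even and we take the Petri divisor, with $s=6+\frac{14g+4}{g(g+2)}$. Thus $6<s<26/3$ for $g\geq4$. Moreover $s\leq22/3$ for $g\geq8$, and $s\leq48/7$ for $g\geq13$. Put
\[
c_g=\frac g{g-1}\cdot\frac{12-s}{26-3s}.
\]

\begin{teo}\label{criterion}
Let $g\geq4$, and let $\Gamma\subset\Mod_g$ have finite index. If $f(\Gamma)\Phi(c_g)<1$, then $\M_\Gamma$ is of general type. The hypothesis holds if $g\geq8$ and $f(\Gamma)\leq1/116$, or if $g\geq13$ and $f(\Gamma)\leq1/55$.
\end{teo}

\begin{proof}
By Proposition \ref{volume} and the continuity of $\Phi$, the class $\kappa-cD$ is pseudo-effective on $X$ for some $c>\frac{12-s}{26-3s}$. Put $x=1/(2c)$ and $y=3/2-x$. The bound on $c$ gives $y>0$ and $\gamma:=13-12x-sy>0$. We have
\[
K^-=x(\kappa-cD)+yE_g+\gamma\lambda+\sum_{i\geq1}(x+yb_i-5)\,\delta_i.
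\]
The last coefficients are positive, because $x+yb_i\geq x+y(12-s)=x+\gamma+5$. Since $\lambda$ is big, so is $K^-$, and Theorem \ref{extend} applies.

For $g\geq8$ we have $c_g\leq4/3$, and for $g\geq13$ we have $c_g\leq39/38$. The series for $\Phi$ gives
\[
\Phi(4/3)=115.54\ldots<116,\qquad\Phi(39/38)=54.93\ldots<55.\qedhere
\]
\end{proof}

\begin{teo}\label{main}
Let $G$ be a finite group such that $\R_{g,G}^G$ is non-empty. Suppose that $g\geq13$ and $|G|\geq60$, or that $g\geq8$ and $|G|\geq200$. Then $\R_{g,G}^G$ has a component of general type. If $G$ is solvable, every component is of general type.

In particular, only finitely many of the non-empty spaces $\R_{g,G}^G$ with $g\geq8$ have no component of general type.
\end{teo}

\begin{proof}
The first two assertions follow from Proposition \ref{density} and Theorem \ref{criterion}. For $g\geq22$ every component is a finite cover of a variety of general type. So an exceptional pair has $8\leq g\leq21$ and $|G|<200$.
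\end{proof}

\subsection{Limits of the theorem}\label{limits}

\begin{rmk}
Solvability cannot be dropped from the statement on all components. Funar and Lochak \cite{FuLo} show that for infinitely many non-abelian finite simple groups $G$ there is a surjection $\rho\colon\Pi\to G$ with characteristic kernel. Such a $\rho$ induces a homomorphism $\Mod_g\to\Out(G)$. This is trivial, since $\Mod_g$ is perfect and $\Out(G)$ is solvable. Hence $\Gamma_\rho=\Mod_g$, and $\R_{g,G}^G$ has a component isomorphic to $\M_g$. For $8\leq g\leq16$ and $|G|\geq200$, this space has both a uniruled component and a component of general type.
\end{rmk}

\begin{rmk}\label{dihedral}
The finiteness statement fails for $g=2,3,4$. Let $G$ be dihedral of order $2p$, with $p$ an odd prime. A connected $G$-cover amounts to a connected double cover together with a point of order $p$ on its Prym variety, up to sign. A general principally polarized abelian variety has only the automorphisms $\pm1$. So a general fibre of $\R_{g,G}^G\to\mathcal A_{g-1}$ is a union of copies of a general fibre of the Prym map.

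For $g=2$ that fibre is a unirational surface, since the Prym variety depends on only four of the six Weierstrass points. For $g=3$ it is a unirational threefold \cite{Ver}. For $g=4$ it is birational to a Kummer threefold, by the trigonal construction of Recillas (see \cite{Don}). None of these is of general type, so no component of $\R_{g,G}^G$ is of general type.
\end{rmk}

\end{document}
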